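\documentclass[12pt]{article}

\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\mm{\mathfrak{m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\val}{val}

\title{On Robbins' Stability Conjecture\\ for Dodgson Condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robbins conjectured that when a determinant is computed by Dodgson condensation in $p$-adic floating point arithmetic, the number of digits lost is at most the largest valuation of a divisor, however many divisions are made. We prove this conjecture, together with its extension to cluster algebras proposed by Buhler and Kedlaya. The main theorem holds over any integral domain, and it is local: the precision needed in one step depends only on the numbers that occur in that step. It rests on an identity that expands the effect of a rounding error over one denominator at a time. Applications are given to the alternating sign matrix expansion of the $\lambda$-determinant, to recurrences of Somos type, and to condensation in real arithmetic.
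\end{abstract}

\section{Introduction}

In 1866 Dodgson \cite{Dodgson} showed how to evaluate the determinant of an $n\times n$ matrix $A=(a_{ij})$ by condensing it one order at a time. With the parameter $\lambda$ added by Robbins and Rumsey \cite{RR}, the rule is to put $C_0(i,j)=1$, $C_1(i,j)=a_{ij}$, and
\begin{align}\label{e-cond}
C_{k+1}(i,j)=\frac{C_k(i,j)\,C_k(i+1,j+1)+\lambda\, C_k(i,j+1)\,C_k(i+1,j)}{C_{k-1}(i+1,j+1)}
\end{align}
for $1\le i,j\le n-k$. When $\lambda=-1$, $C_k(i,j)$ is the $k\times k$ connected minor with upper left corner $(i,j)$. For general $\lambda$ the last entry is the \emph{$\lambda$-determinant}
\begin{align}\label{e-lambda}
\det\nolimits_\lambda A=\sum_E \lambda^{\inv(E)}(1+\lambda^{-1})^{\nu(E)}\prod_{i,j}a_{ij}^{E_{ij}}.
\end{align}
Here $E$ runs over the alternating sign matrices of order $n$, $\inv(E)$ is the inversion number, and $\nu(E)$ is the number of entries $-1$.

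The sum has $A_n=\prod_{i=0}^{n-1}(3i+1)!/(n+i)!$ terms \cite{ZeilASM,Kuperberg}. The same number counts totally symmetric self complementary plane partitions, as conjectured by Mills, Robbins and Rumsey \cite{MRR} and proved by Andrews \cite{Andrews}. Zeilberger \cite{ZeilCT} wrote this count as a constant term, and Xin \cite{Xin} used partial fractions to reduce that constant term, and related sums of minors, to single determinants.

Our subject is a further conjecture of Robbins, which concerns the recurrence behind these numbers. An $N$-digit $p$-adic floating point number records a valuation and $N$ leading digits. When a subtraction cancels leading digits, the vacant places are filled arbitrarily. In this arithmetic a step of \eqref{e-cond} returns
\begin{align}\label{e-pert}
\frac{\alpha\, C_k(i,j)\,C_k(i+1,j+1)+\beta\,\lambda\, C_k(i,j+1)\,C_k(i+1,j)}{C_{k-1}(i+1,j+1)},
\end{align}
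where the $C$'s are the values computed so far, and $\alpha,\beta\in 1+p^N\ZZ_p$ may change from step to step. Each division by a multiple of $p$ can cost digits, and one expects the losses to add up. Robbins \cite{Robbins} found experimentally that they do not.

\begin{conj}[Robbins]\label{c-Robbins}
Let $A$ have entries in $\ZZ_p$, and run \eqref{e-pert} with $\lambda=-1$ and arbitrary $\alpha,\beta\in1+p^N\ZZ_p$ at each step. If all divisors met in the computation have valuation at most $d$, where $d<N$, then the computed value of $C_n(1,1)$ is congruent to $\det A$ modulo $p^{N-d}$.
\end{conj}

Kedlaya and Propp \cite{KP} looked for the same behavior in other recurrences and proved it for number friezes. Buhler and Kedlaya \cite{BK} conjectured it for all recurrences arising from cluster algebras and verified some special cases. They also proved a weak form in which $d$ is multiplied by a constant; for condensation it gives $N-3d$ in place of $N-d$. To our knowledge this is the best earlier bound. A different, differential method for tracking precision in the Somos-4 recurrence is given in \cite{CRV}.

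We prove both conjectures. A small case shows what has to be explained. Take $n=4$, $\lambda=-1$, and let the only error be that $C_2(1,2)$ is multiplied by $1+\eps$. The result then changes by
\begin{align}\label{e-example}
-\eps\,\frac{a_{12}a_{23}-a_{13}a_{22}}{a_{22}\,a_{23}}\,H=\eps H\left(\frac{a_{13}}{a_{23}}-\frac{a_{12}}{a_{22}}\right),
\end{align}
where, in terms of the exact minors,
$$H=\frac{a_{23}\,C_2(2,1)\,C_3(2,2)+a_{22}\,C_2(2,3)\,C_3(2,1)}{C_2(2,2)}.$$
One can check that $H$ is a polynomial in the entries. So of the three divisors through which the error passes, one cancels, and the other two are separated by a partial fraction decomposition. We show that such a separation always exists, to all orders in the errors.

Section 2 states and proves the main theorem, for an arbitrary sequence of cluster mutations. Section 3 applies it to condensation, which settles Conjecture \ref{c-Robbins}, and to recurrences of Somos type. Section 4 turns the result into a polynomial identity and derives an error bound for real and complex matrices.

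\section{Error reduction identities}

Throughout, $K$ is a field, $R$ is a subring of $K$, and $I$ is an ideal of $R$. We write $R^\times$ for the group of units and $[a]_+=\max(a,0)$.

We recall the definitions of Fomin and Zelevinsky \cite{FZ1}. Let $V_0\subseteq V$ be finite sets. A \emph{seed} $\Sigma=(x,B)$ consists of algebraically independent variables $x=(x_i)_{i\in V}$ and an integer matrix $B=(b_{ij})_{i\in V,\,j\in V_0}$ whose $V_0\times V_0$ part is skew-symmetrizable. In particular $b_{jj}=0$, and $b_{jk}=0$ if and only if $b_{kj}=0$. For $j\in V_0$ put
$$M_j^{\pm}=\prod_{i\in V}x_i^{[\pm b_{ij}]_+},\qquad P_j=M_j^++M_j^-.$$
The \emph{mutation} $\mu_k$, for $k\in V_0$, replaces $x_k$ by $x_k'=P_k/x_k$ and $B$ by $B'$, where
\begin{align}\label{e-mut}
b'_{ij}=\begin{cases}-b_{ij}&\text{if } k\in\{i,j\},\\
b_{ij}+\sgn(b_{ik})\,[b_{ik}b_{kj}]_+&\text{otherwise.}\end{cases}
\end{align}

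Fix a seed $\Sigma_0$ and indices $k_1,\dots,k_T\in V_0$. Put $\Sigma_t=\mu_{k_t}\Sigma_{t-1}$, and let
$$J_t=\{k_{t+1},\dots,k_T\}$$
be the set of indices still to be mutated after step $t$. The $i$-th variable $X_{i,t}$ of $\Sigma_t$ is a Laurent polynomial in the variables of $\Sigma_0$, and only the $x_j$ with $j\in J_0$ occur in it with negative exponents. This is the Laurent phenomenon; it also follows from Lemma \ref{l-upper} below.

A \emph{perturbed run} is a sequence $\xi(0),\dots,\xi(T)\in K^V$ in which step $t$ changes only the coordinate $k=k_t$, by the rule
\begin{align}\label{e-run}
\xi_k(t)=\frac{\alpha_t\,M_k^+(\xi(t-1))+\beta_t\,M_k^-(\xi(t-1))}{\delta_t},\qquad \delta_t:=\xi_k(t-1)\ne0.
\end{align}
The monomials are those of $\Sigma_{t-1}$, and $\alpha_t,\beta_t\in K$. We call $X_{i,t}(\xi(0))$ the \emph{exact value} of $\xi_i(t)$.

Let $D_t$ be the set of those operands and results of step $t$ that serve as a divisor at some step. That is, $D_t$ consists of $\delta_t$ and of the numbers $\xi_j(t)$ with $j\in J_t$ such that $j=k$ or $b_{jk}\ne0$ in $\Sigma_{t-1}$.

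The starting point $\xi(0)$ is said to be \emph{admissible} if it lies in $R^V$ and the set $S=\{j\in J_0:\xi_j(0)\notin R^\times\}$ satisfies, in the seed $\Sigma_0$,
\begin{align}\label{e-adm}
b_{ij}=0\quad(i,j\in S),\qquad P_j(\xi(0))\in\xi_j(0)R\quad(j\in S).
\end{align}
For example, $\xi(0)\in R^V$ is admissible if its coordinates in $V_0$ are units.

The following is our main result. Its proof occupies the end of this section.

\begin{thm}\label{t-main}
Consider a perturbed run with admissible starting point. Suppose that for every $t$ we have $\alpha_t,\beta_t\in R^\times$ and
\begin{align}\label{e-hyp}
\frac{\alpha_t-1}{\delta}\in I,\qquad \frac{\beta_t-1}{\delta}\in I\qquad\text{for all }\delta\in D_t.
\end{align}
Then all computed values and all exact values lie in $R$, and
$$\xi_i(t)\equiv X_{i,t}(\xi(0))\pmod I\qquad(i\in V,\ 0\le t\le T).$$
\end{thm}

Now let $R$ be a discrete valuation ring, with maximal ideal $\mm$ and valuation $\val$. Step $t$ has \emph{precision} $N_t\ge1$ if $\alpha_t,\beta_t\in1+\mm^{N_t}$. Part (ii) below is the stability conjectured by Buhler and Kedlaya.

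\begin{cor}\label{c-dvr}
Let $R$ be a discrete valuation ring and let $\xi(0)$ be admissible.
\begin{enumerate}
\item[(i)] Let $e\ge0$. If each step $t$ has precision at least $e+\max_{\delta\in D_t}\val(\delta)$, and at least $1$, then all computed values are correct modulo $\mm^e$.
\item[(ii)] If all steps have precision $N$ and $d=\max_t\val(\delta_t)\le N$, then all computed values are correct modulo $\mm^{N-d}$.
\item[(iii)] If the exact values of the divisors have valuation at most $d$, and all steps have precision $N>2d$, then no division by zero occurs and all computed values are correct modulo $\mm^{N-d}$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is Theorem \ref{t-main} with $I=\mm^e$. Part (ii) follows, because each element of $D_t$ is one of the $\delta_u$. For (iii), suppose that $\delta_1,\dots,\delta_t$ have the same valuations as their exact values. By (ii), applied to the first $t$ steps, $\delta_{t+1}$ is correct modulo $\mm^{N-d}$. Since $N-d>d$, it too has the same valuation as its exact value. The claim follows by induction.
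\end{proof}

If only one value is wanted, $d$ may be taken over the divisors on which that value depends. Indeed, if step $t+1$ does not use the result of step $t$, then $k_t\ne k_{t+1}$ and $b_{k_tk_{t+1}}=0$. The two steps can then be interchanged without altering either of them. So the steps that are not needed can be moved to the end and deleted.

\medskip
To prove Theorem \ref{t-main} we first add principal coefficients \cite{FZ4}. For each $j\in V_0$, append to the matrix of $\Sigma_0$ a new row, equal to the unit vector $e_j$, and a new variable $y_j$. Let $Y$ be the set of new indices, and from now on include $Y$ in $V$. Give the new coordinates the value $1$ in every $\xi(t)$. The old rows mutate as before, and setting all $y_j=1$ recovers the old $X_{i,t}$. Thus neither the run nor the exact values change.

For a row vector $w\in\ZZ^V$ we write $\gamma^wx=(\gamma^{w_i}x_i)_{i\in V}$, and we give the monomial $x^a$ the \emph{$w$-degree} $w\cdot a$. The $w$-degrees of $M_j^+$ and $M_j^-$ differ by $(wB)_j$. The purpose of the new rows is the next lemma.

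\begin{lem}\label{l-rows}
In each seed $\Sigma_t$, and for each $s\in V_0$, there is $w^{(s)}\in\ZZ^V$ with $w^{(s)}B=e_s$.
\end{lem}

\begin{proof}
The assertion is that the rows of $B$ generate $\ZZ^{V_0}$, which is clear for $\Sigma_0$. The second case of \eqref{e-mut} can be written as
$$b'_{ij}=b_{ij}+[b_{ik}]_+\,b_{kj}+b_{ik}\,[-b_{kj}]_+ .$$
So a mutation adds integer multiples of row $k$ to the other rows, adds integer multiples of column $k$ to the other columns, and negates row $k$ and column $k$. These operations preserve the assertion.
\end{proof}

Let $\Sigma$ be one of the seeds $\Sigma_t$, and let $J\subseteq V_0$. Define $U_J(\Sigma)$ to be the set of $f\in\ZZ[x_i^{\pm1}:i\in V]$ with the following two properties.
\begin{enumerate}
\item[(U1)] Only variables with index in $J\cup Y$ occur in $f$ with negative exponents.
\item[(U2)] For all $j\in J$ and $r\ge1$, the coefficient $[x_j^{-r}]f$ is divisible by $P_j^r$ in the ring of Laurent polynomials.
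\end{enumerate}
Every $x_i$ lies in $U_J(\Sigma)$. If $j\notin J$, then (U1) makes the condition (U2) for $j$ vacuous. Hence
\begin{align}\label{e-incl}
U_J(\Sigma)\subseteq U_{J'}(\Sigma)\qquad\text{for } J\subseteq J'.
\end{align}

We use one result of Berenstein, Fomin and Zelevinsky \cite[Corollary 1.9]{BFZ}. The \emph{upper bound} of a seed is the ring of functions that are Laurent polynomials over $\ZZ$ in the variables of the seed and also in the variables of each of its one-step mutations. Their result says that if the matrix of the seed has full column rank, then the upper bound is invariant under mutation.

\begin{lem}\label{l-upper}
If $k\in J$, then $U_J(\mu_k\Sigma)=U_J(\Sigma)$ as sets of rational functions.
\end{lem}

\begin{proof}
Expand a Laurent polynomial $f$ in powers of $x_j$:
\begin{align}\label{e-expand}
f=\sum_r c_r\,x_j^r=\sum_r c_rP_j^r\,(x_j')^{-r}.
\end{align}
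This shows that (U2) holds for $j$ exactly when $f$ is a Laurent polynomial in the variables of $\mu_j\Sigma$. Therefore (U2) describes the upper bound of the seed obtained from $\Sigma$ by keeping only the columns in $J$. These columns are independent by Lemma \ref{l-rows}, and deleting the other columns commutes with $\mu_k$. So (U2) is invariant under $\mu_k$.

For (U1), take $j=k$ in \eqref{e-expand} and let $i\ne k$. The variable $x_i$ does not divide the polynomial $P_k$. So its lowest exponent is the same in $c_r$ as in $c_rP_k^r$.
\end{proof}

Since $J_{t-1}=J_t\cup\{k_t\}$, Lemma \ref{l-upper} and \eqref{e-incl} give the chain
\begin{align}\label{e-chain}
U_{J_T}(\Sigma_T)\subseteq\cdots\subseteq U_{J_1}(\Sigma_1)\subseteq U_{J_0}(\Sigma_0).
\end{align}

The next identity is the heart of the proof. It says that a rescaling which disturbs a single exchange polynomial produces a single denominator.

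\begin{lem}\label{l-key}
Let $w\in\ZZ^V$ and $s\in J$, and suppose that $(wB)_j=0$ for all $j\in J\setminus\{s\}$. For each $f\in U_J(\Sigma)$ there are an integer $c\ge0$ and elements $f_1,\dots,f_l\in U_J(\Sigma)$ such that
\begin{align}\label{e-key}
(1+\eps)^c f\big((1+\eps)^wx\big)=f(x)+\sum_{r=1}^l f_r(x)\left(\frac{\eps}{x_s}\right)^{r}.
\end{align}
If $(wB)_j=0$ for all $j\in J$, the same holds with $1$ in place of the denominator $x_s$.
\end{lem}

\begin{proof}
Write $f=\sum_a u_ax^a$, and choose $c$ so that $c+w\cdot a\ge0$ whenever $u_a\ne0$. The left side of \eqref{e-key} is then a polynomial in $\eps$, in which $\eps^r$ has the coefficient
$$g_r=\sum_a\binom{c+w\cdot a}{r}u_ax^a.$$
We must show that $f_r=x_s^rg_r$ lies in $U_J(\Sigma)$. Property (U1) is clear.

Let $j\in J$ with $(wB)_j=0$. Then $P_j$ is homogeneous for the $w$-degree, so each homogeneous component of $f$ satisfies (U2) for $j$. As $g_r$ is an integer combination of these components, it satisfies (U2) for $j$ as well. This proves the last sentence of the lemma. It also gives (U2) for $f_r$ when $j\ne s$.

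It remains to treat $j=s$. Let $m\ge1$, and write $[x_s^{-m-r}]f=P_s^{m+r}h$. In the ring of power series in $\eps$ with Laurent polynomial coefficients, we have
$$P_s\big((1+\eps)^wx\big)=P_s(x)+\eps Q$$
for some $Q$. Hence the coefficient of $x_s^{-m-r}$ on the left side of \eqref{e-key} is a multiple of $(P_s+\eps Q)^{m+r}$ in that ring. In such a multiple the coefficient of $\eps^r$ is divisible by $P_s^m$. This coefficient is $[x_s^{-m-r}]g_r=[x_s^{-m}]f_r$, as required.
\end{proof}

Lemma \ref{l-key} was suggested by the Poisson brackets of Gekhtman, Shapiro and Vainshtein \cite{GSV}. Roughly speaking, the rescaling by $w^{(s)}$ is the Hamiltonian flow of $\log x_s$, and its first order term is $\{x_s,f\}/x_s$. We do not use this interpretation.

Call a point $\xi\in K^V$ \emph{integral} for $(\Sigma,J)$ if $\xi_i\ne0$ for all $i\in J\cup Y$ and $f(\xi)\in R$ for all $f\in U_J(\Sigma)$. By (U1) these values are defined, even if some other coordinates of $\xi$ vanish.

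\begin{prop}\label{p-move}
Let $\xi$ be integral for $(\Sigma,J)$, let $w\in\ZZ^V$, and let $\gamma\in R^\times$. Suppose that $\gamma-1\in I$, and that $\gamma-1\in\xi_sI$ for each $s\in J$ with $(wB)_s\ne0$. Then $\gamma^w\xi$ is integral for $(\Sigma,J)$, and
$$f(\gamma^w\xi)\equiv f(\xi)\pmod I\qquad\text{for all } f\in U_J(\Sigma).$$
\end{prop}

\begin{proof}
By Lemma \ref{l-rows} we can write
$$w=\widetilde w+\sum_{s\in J}(wB)_s\,w^{(s)},\qquad\text{where }(\widetilde wB)_j=0\text{ for all }j\in J.$$
Apply the nonzero summands one after another. Each of them multiplies the coordinates by units of $R$, so the conditions on $\gamma$ remain in force. It is therefore enough to treat one summand.

For one summand Lemma \ref{l-key} applies. Evaluate \eqref{e-key} at $x=\xi$ and $\eps=\gamma-1$. All $f_r(\xi)$ lie in $R$, and $\eps/\xi_s$ (or $\eps$, for the summand $\widetilde w$) lies in $I$. Thus $\gamma^cf(\gamma^w\xi)\in f(\xi)+I$. Finally, $\gamma^c$ is a unit congruent to $1$ modulo $I$.
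\end{proof}

\begin{lem}\label{l-start}
An admissible starting point is integral for $(\Sigma_0,J_0)$.
\end{lem}

\begin{proof}
For $j\in J_0$ the coordinate $\xi_j(0)$ is a divisor in the run, so it is nonzero. In $\Sigma_0$ we have $P_j=y_jM+M'$, where $M$ and $M'$ are coprime monomials free of all the $y$'s. Hence the $P_j$ are pairwise non-associate primes in the ring of Laurent polynomials. By \eqref{e-adm}, the $P_j$ with $j\in S$ do not involve any $x_i$ with $i\in S$.

Expand $f\in U_{J_0}(\Sigma_0)$ as $\sum_{r\in\ZZ^S}c_r\prod_{j\in S}x_j^{r_j}$, with $c_r$ free of these variables. By (U2), $c_r$ is divisible by $P_j^{-r_j}$ whenever $r_j<0$, and so by the product of these powers. Therefore
$$f=\sum_r h_r\prod_{j:\,r_j\ge0}x_j^{r_j}\prod_{j:\,r_j<0}\left(\frac{P_j}{x_j}\right)^{-r_j}$$
with Laurent polynomials $h_r$. No variable divides any $P_j$. So by (U1), negative exponents occur in $h_r$ only at indices in $(J_0\setminus S)\cup Y$. The corresponding coordinates of $\xi(0)$ are units, and \eqref{e-adm} gives $f(\xi(0))\in R$.
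\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
We prove by induction on $t$ that $\xi(t)$ is integral for $(\Sigma_t,J_t)$ and that, for $t\ge1$,
\begin{align}\label{e-step}
f(\xi(t))\equiv f(\xi(t-1))\pmod I\qquad\text{for all } f\in U_{J_t}(\Sigma_t).
\end{align}
On the left $f$ is expanded in the variables of $\Sigma_t$, and on the right in those of $\Sigma_{t-1}$, which is possible by \eqref{e-chain}. The theorem then follows by applying \eqref{e-step} repeatedly to $f=X_{i,t}$. The case $t=0$ is Lemma \ref{l-start}.

Let $t\ge1$. Write $k=k_t$, $\beta=\beta_t$ and $\gamma=\alpha_t/\beta_t$, and let $B,B'$ be the matrices of $\Sigma_{t-1},\Sigma_t$. By \eqref{e-hyp}, both $\beta-1$ and $\gamma-1$ lie in $\delta I$ for every $\delta\in D_t$. They also lie in $I$, because $\delta_t\in R$ by the induction hypothesis. We split step $t$ into a rescaling, an exact mutation, and two more rescalings.

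i) Choose $w$ with $wB=e_k$, and put $\eta=\gamma^w\xi(t-1)$. Since $\gamma-1\in\delta_tI$, Proposition \ref{p-move} shows that $\eta$ is integral for $(\Sigma_{t-1},J_{t-1})$ and that $f(\eta)\equiv f(\xi(t-1))$ for all $f\in U_{J_{t-1}}(\Sigma_{t-1})$.

ii) Let $\eta'$ be obtained from $\eta$ by replacing $\eta_k$ with $P_k(\eta)/\eta_k$. If $M_k^-$ has $w$-degree $a$, then $M_k^+$ has $w$-degree $a+1$. Comparing with \eqref{e-run}, we find
$$\eta'_k=\gamma^{a-w_k}\,\frac{\gamma M_k^+(\xi(t-1))+M_k^-(\xi(t-1))}{\delta_t}=\gamma^{a-w_k}\beta^{-1}\xi_k(t).$$
Let $w'$ be $w$ with its $k$-th entry replaced by $a-w_k$. Then
\begin{align}\label{e-back}
\xi(t)=\beta^{e_k}\gamma^{-w'}\eta'.
\end{align}
In particular $\eta'_j$ is a unit multiple of $\xi_j(t)$ for every $j$, and so it is nonzero for $j\in J_t\cup Y$.

For $f\in U_{J_t}(\Sigma_t)$, the expansion in $\Sigma_{t-1}$ comes from the expansion in $\Sigma_t$ by substituting $x_k'=P_k/x_k$. Negative powers of $x_k'$ occur only if $k\in J_t$, and in that case $P_k(\eta)\ne0$. Hence $f(\eta')=f(\eta)$. Thus $\eta'$ is integral for $(\Sigma_t,J_t)$.

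iii) Let $j\in J_t$. Suppose first that $j\ne k$ and $b_{jk}=0$. Then $b_{kj}=0$ and column $j$ is not changed by $\mu_k$. So $(w'B')_j=(wB)_j=0$ and $(e_kB')_j=0$. For every other $j\in J_t$ we have $\xi_j(t)\in D_t$, so that $\beta-1$ and $\gamma-1$ lie in $\eta'_jI$.

Therefore Proposition \ref{p-move}, for $(\Sigma_t,J_t)$, applies to each of the two rescalings in \eqref{e-back}. It shows that $\xi(t)$ is integral and that $f(\xi(t))\equiv f(\eta')$ for all $f\in U_{J_t}(\Sigma_t)$. Together with i) and ii), this is \eqref{e-step}.
\end{proof}

\section{Applications: condensation and Somos recurrences}

We return to \eqref{e-pert}. Its divisors are the computed values $C_k(i,j)$ with $0\le k\le n-2$ and $2\le i,j\le n-k$. They are assumed to be nonzero. We say that a divisor \emph{occurs} in a step if it is one of the five operands or the result.

\begin{thm}\label{t-cond}
Let $\lambda\in R^\times$, and let $A$ be an $n\times n$ matrix over $R$ such that $1+\lambda\in a_{ij}R$ for $2\le i,j\le n-1$. This condition always holds when $\lambda=-1$. Run \eqref{e-pert}, and suppose that at each step $\alpha,\beta\in R^\times$ and $\alpha-1,\beta-1\in\delta I$ for every divisor $\delta$ occurring in that step. Then each computed $C_k(i,j)$ lies in $R$ and is congruent modulo $I$ to the $\lambda$-determinant of the corresponding connected submatrix of $A$.
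\end{thm}

\begin{proof}
Condensation is a case of the octahedron recurrence, whose description by mutations is well known; see \cite{Speyer}. We give the details, since the boundary matters here.

For $v=(r,s)\in\ZZ^2$ put $|v|=|r|+|s|$. Let $V=\{v:|v|\le n-1\}$ and $V_0=\{v:|v|\le n-2\}$, and place $C_k(i,j)$ at the point
$$(i+j+k-n-2,\ j-i).$$
The entries of $A$ fill the points of $V$ with $|v|\equiv n-1\pmod 2$. The values $C_0(i,j)$ with $2\le i,j\le n$ fill the remaining points.

Stage $k$ of the computation, for $1\le k\le n-1$, visits the points $v$ with $|v|\le n-k-1$ and $|v|\equiv n-k-1\pmod 2$. At each of them it replaces a value $C_{k-1}$ by a value $C_{k+1}$. The first product in \eqref{e-pert} is taken over the neighbors $v\pm(1,0)$, and the second over the neighbors $v\pm(0,1)$.

Multiply every value placed at $(r,s)$ by the unit $\lambda^{s(s-1)/2}$. Since $s(s-1)/2$ has second difference $1$, this removes $\lambda$ from \eqref{e-pert}. Define the initial matrix $B$ by
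$$b_{uv}=\begin{cases}(-1)^{|v|}&\text{if }u=v\pm(1,0),\\ -(-1)^{|v|}&\text{if }u=v\pm(0,1),\\0&\text{otherwise.}\end{cases}$$
Its $V_0\times V_0$ part is skew-symmetric. Mutate at the points in the order in which they are visited.

We claim that just before stage $k$, every column $v$ with $|v|\le n-k-1$ equals $(-1)^{k-1}$ times its initial value. Assume this for $k$. The points visited in stage $k$ are pairwise non-adjacent, so each of their columns is simply negated during the stage.

Now let $v$ be a point with $|v|\le n-k-2$ that is not visited in stage $k$. All four neighbors $z$ of $v$ are visited, so the four entries $b_{zv}$ are negated. Any other entry $b_{uv}$ changes by
$$\sum_z\sgn(b_{uz})\,[b_{uz}b_{zv}]_+.$$
For $u=v$ or $u=2z-v$ the product $b_{uz}b_{zv}$ is negative and contributes nothing. For $u=v+(\pm1,\pm1)$ the two common neighbors of $u$ and $v$ contribute $+1$ and $-1$. Hence these entries do not change, and the claim holds for $k+1$.

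By the claim, the computation is a perturbed run in the sense of \eqref{e-run}. Its starting point is admissible. Indeed, the set $S$ consists of positions of entries $a_{ij}$ with $2\le i,j\le n-1$. These positions are pairwise non-adjacent. The four neighbors of such a position $v=(r,s)$ hold values $C_0$, so that
$$P_v(\xi(0))=\lambda^{s(s-1)}(1+\lambda).$$
Thus \eqref{e-adm} holds, and Theorem \ref{t-main} applies.

Finally, the exact values are the $\lambda$-determinants, up to the unit factors introduced above. This is so because both are Laurent polynomials in the entries, and both satisfy \eqref{e-cond} for a matrix of indeterminates.
\end{proof}

\begin{cor}
Conjecture \ref{c-Robbins} is true, over $\ZZ_p$ and over any discrete valuation ring.
\end{cor}

\begin{proof}
Apply Theorem \ref{t-cond} with $\lambda=-1$ and $I=\mm^{N-d}$.
\end{proof}

Rounding the entries of $A$ to $N$ digits beforehand does no harm, since it changes $\det A$ by a multiple of $p^N$.

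The exponent $N-d$ cannot be improved. Let $1\le d<N$, and let $A$ be the $3\times3$ matrix with central entry $p^d$ and all other entries $1$, so that $\det A=0$. Take $\beta=1+p^N$ in the step that computes $C_2(1,1)$, and make no other error. The computed determinant is $p^{N-d}(1-p^d)$.

\medskip
Our second application is to sequences. Let $c_1,\dots,c_{\ell-1}$ be integers with $c_i=c_{\ell-i}$, and consider
\begin{align}\label{e-somos}
u_{m+\ell}\,u_m=\prod_{i=1}^{\ell-1}u_{m+i}^{[c_i]_+}+\prod_{i=1}^{\ell-1}u_{m+i}^{[-c_i]_+}.
\end{align}
The choices $(1,-2,1)$ and $(1,-1,-1,1)$ give Somos-4 and Somos-5, and the two-term Gale--Robinson recurrences are also of this form. Fordy and Marsh \cite{FM} construct a skew-symmetric $\ell\times\ell$ matrix for which the mutations at $1,2,\dots,\ell,1,2,\dots$ have exactly the exchange relations \eqref{e-somos}. So Corollary \ref{c-dvr} gives the following.

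\begin{cor}
Let $u_1,\dots,u_\ell$ be units of a discrete valuation ring, and compute $u_{\ell+1},\dots,u_{\ell+T}$ from \eqref{e-somos} with precision $N$. If the computed terms $u_1,\dots,u_T$ have valuation at most $d\le N$, then all computed terms are correct modulo $\mm^{N-d}$, however large $T$ is.
\end{cor}

\section{By Passing to the Generic Case}

Theorem \ref{t-cond} allows any ring $R$, so we may choose the smallest ring for which its hypotheses hold. This gives the general form of the partial fraction decomposition \eqref{e-example}.

Take $\lambda=-1$ and number the steps of \eqref{e-pert}, with factors $\alpha_t,\beta_t$ at step $t$. By the \emph{error quotients} we mean the numbers $(\alpha_t-1)/\delta$ and $(\beta_t-1)/\delta$, where $\delta$ is a computed divisor occurring in step $t$.

\begin{thm}\label{t-generic}
For each $n$ there is a polynomial $\Phi_n$ with integer coefficients, in the $a_{ij}$, the $\alpha_t^{\pm1}$, the $\beta_t^{\pm1}$ and the error quotients, with the following properties. Every monomial of $\Phi_n$ contains an error quotient. Over any field, whenever all $\alpha_t$, $\beta_t$ and divisors are nonzero, the computed determinant equals $\det A+\Phi_n$.
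\end{thm}

\begin{proof}
First let the $a_{ij},\alpha_t,\beta_t$ be indeterminates, and let $K$ be the field they generate over $\QQ$. The divisors are nonzero, because at $\alpha_t=\beta_t=1$ they become minors of a generic matrix. Let $R$ be the ring generated by the $a_{ij}$, the $\alpha_t^{\pm1}$, the $\beta_t^{\pm1}$ and the error quotients. Let $I$ be the ideal generated by the error quotients. By Theorem \ref{t-cond}, the computed determinant lies in $\det A+I$. This provides $\Phi_n$.

Now take values in any field as in the statement, and localize $\ZZ[a_{ij},\alpha_t^{\pm1},\beta_t^{\pm1}]$ at the kernel of this specialization. By induction on the steps, every generic computed value lies in the local ring and specializes to the actual computed value, and every generic divisor is a unit there. So the identity specializes.
\end{proof}

In ordinary floating point arithmetic each operation is exact up to a factor close to $1$, and a step of condensation again has the form \eqref{e-pert}. We obtain an archimedean version of Robbins' bound.

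\begin{cor}
For each $n$ there is a constant $\kappa_n$ with the following property. Let $A$ be a real or complex $n\times n$ matrix with all $|a_{ij}|\le1$. Suppose that all computed divisors have absolute value at least $\rho>0$, and that
$$|\alpha_t-1|,\ |\beta_t-1|\le\eps\le\min(\rho,1/2)\qquad\text{for all } t.$$
Then the computed determinant differs from $\det A$ by at most $\kappa_n\,\eps/\rho$.
\end{cor}

\begin{proof}
All arguments of $\Phi_n$ have absolute value at most $2$, and the error quotients have absolute value at most $\eps/\rho\le1$. Every monomial of $\Phi_n$ contains an error quotient.
\end{proof}

Thus for fixed $n$ the error grows only like the first power of $1/\rho$, even when many divisors are small at once. We have not estimated $\kappa_n$.

The proof of Theorem \ref{t-main} uses that each exchange polynomial has two terms, so that one rescaling accounts for the ratio $\alpha_t/\beta_t$. It does not cover three-term rules such as the condensation of Pfaffians, by which general sums of maximal minors could be evaluated. We leave open the exact loss of precision for those rules.

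\end{document}
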